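# Laplacian growth and wave functions of a quantum Hall droplet in any even dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the semiclassical wave functions at the edge of an electronic droplet on the lowest Landau level in $\mathbb C^d$, in a nonuniform magnetic field without symmetry. Every state of the outermost shell is an explicit superposition of Gaussian beams running along holomorphic discs attached to the edge. The density of the shell is a Gaussian ridge whose height obeys D'Arcy's law. These statements are proved, with error bounds, whenever the edge is regular. We also prove that it is regular at all times if the magnetic potential is real-analytic and strongly convex.

---

In Laplacian growth an interface moves along the gradient of a harmonic pressure. The standard example is the Saffman–Taylor problem, in which one fluid displaces a much more viscous one in a thin cell. If $w(z)$ maps the viscous domain conformally onto $|w|>1$, the pressure is $-\frac12\log|w|$, and D'Arcy's law gives the normal velocity $v_n=\frac12|w'|$.

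Agam, Bettelheim, Wiegmann and Zabrodin [1] found this law in a planar quantum Hall droplet. They showed that the last electron added to the droplet has the distribution

$$|\psi_n|^2\simeq\frac{|w'(z)|}{\pi\sqrt{2\pi\hbar}}\,e^{-2\mathcal A/\hbar},\tag{1}$$

where the action $\mathcal A$ vanishes on the edge. The planar theory is now rigorous. Convergence to harmonic measure was proved in [2]. Hedenmalm and Wennman [3] established (1) with all its corrections, and further developments are in [4–6].

Quantum Hall droplets exist in every even dimension [7], but much less is known about them in $\mathbb C^d$ with $d>1$. Berman [8] found the bulk density. The edge profile of the total density was obtained for sums of planar potentials and for rotation invariant potentials [9], and for partial Bergman kernels with circle symmetry [10]. One step of growth changes that profile only by a relative amount $\hbar^{1/2}$, so its leading term does not determine the step. We know of no counterpart of (1) for $d>1$ without symmetry.

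This letter has two aims. The first is to obtain that counterpart, for the individual wave functions as well as for the density. Its hypothesis, regularity of the edge, is for $d=1$ the usual assumption of an analytic Jordan curve. The second is to verify the hypothesis at all times for all real-analytic strongly convex potentials.

We begin with the droplet. Let $Q$ be a continuous real function on $\mathbb C^d$ with $Q/\log|z|\to\infty$. The lowest level in the magnetic field $g=(\partial_j\bar\partial_kQ)$ consists of the states $Pe^{-Q/2\hbar}$ with $P$ holomorphic. Put $\langle P,P'\rangle=\int P\bar P'e^{-Q/\hbar}dv$, with $dv$ the Lebesgue measure.

The droplet fills the space $\mathcal P_n$ of polynomials of degree at most $n$. One step of growth adds the *shell* $\mathcal G_n=\mathcal P_n\ominus\mathcal P_{n-1}$ of orthogonal polynomials of degree $n$. For an orthonormal basis $\psi_j$ of the shell, the density increases by

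$$\sigma_n=\sum_j|\psi_j|^2e^{-Q/\hbar}.\tag{2}$$

We let $\hbar\to0$ with $t=n\hbar$ fixed, and write $m=d-1$. Then $\dim\mathcal G_n\asymp\hbar^{-m}$.

Let $\check Q$ be the largest plurisubharmonic function below $Q$ that is at most $t\log|z|^2+O(1)$ at infinity. The classical droplet is $S_t=\{\check Q=Q\}$. Let $H\subset\mathbb P^d$ be the hyperplane at infinity. We call the edge *regular* at time $t$ if there is a real-analytic embedding $\Phi$ of $\{|u|>1-\epsilon\}\cup H$ in $\mathbb P^d$ with the following properties.

- For each unit vector $p$, the map $\gamma_p(w)=\Phi(wp)$ is holomorphic in $w$, and $\gamma_p=r(p)pw+O(1)$ with $r>0$. The region $|u|>1$ is mapped onto the unbounded component of $\mathbb C^d\setminus S_t$, and the collar $|u|\le1$ is mapped into $S_t$.
- On $\Phi(|u|\ge1)$, $\check Q$ equals a function $V$ that is harmonic on each curve $\gamma_p$. With $G=\log|w|^2$, the function $V-tG$ is real-analytic on the whole image of $\Phi$.
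- Near the edge $\Gamma=\Phi(|u|=1)$, $Q$ is real-analytic and $g>0$. The action $R=Q-V$ vanishes on $\Gamma$ together with its gradient.

Thus $\Phi$ replaces the conformal map. We call the curves $\gamma_p$ *leaves* and label them by their points $p\in H$. Their circles $w=e^{i\theta}$ are the *orbits*.

Since $V$ is plurisubharmonic outside the droplet and harmonic on the leaves, $X=w\gamma_p'$ is a null vector of $\partial\bar\partial V$. By analyticity this holds in the collar too. Hence the components of $\partial V$ are holomorphic along each leaf. Also, the closed form $\frac i{2\pi}\partial\bar\partial V$ is the pull-back of a form $\omega$ on the space of leaves $H$.

Write $R=aG^2+O(G^3)$. On $\Gamma$ we have $g=\partial\bar\partial V+2a\,\partial G\otimes\bar\partial G$ and $XG=1$. It follows that $\omega>0$ and that, with $\nu=\omega^m/m!$,

$$2a=|X|_g^2=|\partial G|_g^{-2},\qquad \det g\;dv=\tfrac12\pi^m|X|_g^2\,dG\,d\theta\,d\nu\quad\text{on }\Gamma.\tag{3}$$

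One ingredient has no planar analogue. Following the leaves from $H$ to a point $z$ gives a real-linear map $\xi\mapsto\alpha\xi+\beta\bar\xi$ from $T_pH$ to the normal space of the leaf at $z$. It preserves $\omega$, so $|\alpha\xi|^2-|\beta\bar\xi|^2=|\xi|^2$ and $\alpha$ is invertible. Put

$$\mu=\alpha^{-1}\beta,\qquad J=\det(1-\mu\bar\mu).$$

The tensor $\mu$ is the analogue of the Bland–Duchamp deformation tensor [14]. We shall see that $0<J\le1$. On each leaf let $f_p(w)$ be holomorphic and free of zeros, including at $w=\infty$, with

$$|f_p|^2=\det g\;|\partial G|_g\,J^{1/2}\quad\text{on the orbit.}\tag{4}$$

These moduli form a smooth function $|f|^2$ on the image of $\Phi$. Set $c_\hbar^2=(\pi\hbar)^{-d}\sqrt{\hbar/2\pi}$.

Equation (13) below attaches to each leaf a Gaussian beam $\Psi_p$. For $P\in\mathcal P_n$ let $a_P(p)$ be the limit of $P/\Psi_p$ at infinity along the leaf. It depends only on the part $\hat P$ of degree $n$:

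$$|a_P(p)|^2=\frac{|\hat P(p)|^2e^{-V_\infty(p)/\hbar}}{c_\hbar^2\,|f_p(\infty)|^2},\qquad V_\infty(p)=\lim_{\lambda\to\infty}\big(V(\lambda p)-t\log|\lambda|^2\big).$$

**Theorem 1.** *Let the edge be regular at time $t$. Then $\|\Psi_p\|=1+O(\hbar^{1/2})$, and every $\psi\in\mathcal G_n$ satisfies*

$$\Big\|\psi-\hbar^{-m}\!\int_Ha_\psi(p)\,\Psi_p\,d\nu(p)\Big\|\le C\hbar^{1/2}\|\psi\|,\tag{5}$$

$$\|\psi\|^2=\big(1+O(\hbar^{1/2})\big)\,\pi^d\sqrt{2\pi\hbar}\int_H\frac{|\hat\psi|^2e^{-V_\infty/\hbar}}{|f_p(\infty)|^2}\,d\nu .\tag{6}$$

*Let $\Omega$ be the exterior of $\Gamma$ together with a thin fixed inner collar. Define $\sigma=c_\hbar^2|f|^2J^{-1/2}e^{-R/\hbar}$ on $\Omega$ and $\sigma=0$ elsewhere. Then*

$$\sigma_n=\sigma+O(\hbar^{1/4})\,c_\hbar^2\,e^{-(Q-\check Q)/\hbar}\quad\text{uniformly on }\Omega,\tag{7}$$

$$\int_{\mathbb C^d}|\sigma_n-\sigma|\,dv\le C\hbar^{1/2}\dim\mathcal G_n.\tag{8}$$

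**Theorem 2.** *Let $Q$ be real-analytic, with real Hessian bounded below by a positive constant. Then for every $t>0$ the droplet is diffeomorphic to a closed ball and its edge is regular. The edge moves according to*

$$\partial_tG+|\partial G|_g^2=0\quad\text{on }\Gamma.\tag{9}$$

Equation (9) is D'Arcy's law in the metric $g$. The pressure $-G/4$ vanishes on the edge and is harmonic on the leaves. For $d=1$ and $g=1$ we have $J=1$, $|f|^2=|w'|$ and $R=2\mathcal A$. Then (7) is (1), and (9) is $v_n=\frac12|w'|$.

The classical flow is the Monge–Ampère growth of [11], where regularity was proved while the leaves are small. The discs in Theorem 2 are weighted versions of Lempert's discs. Related foliations appear in the interpolation of convex functions [12]. The planar convex case is treated in [13].

The reason for Theorem 1 is that an electron on the edge drifts along an orbit, and each orbit bounds a holomorphic disc. On this disc one can argue as in the plane. Across it, the state is a Gaussian squeezed by $\mu$.

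The proof has three steps. We construct the beams, show by Stokes' formula that they are almost orthogonal to $\mathcal P_{n-1}$, and show that they span the shell. Below, $c$ and $C$ are positive constants independent of $\hbar$ and $p$. All local choices can be made continuously on finitely many patches of $H$, which gives uniformity and measurability in $p$.

*First we construct the beams.* Fix $p$, and take affine coordinates $\xi\in\mathbb C^m$ on $H$, centered at $p$, with $\omega=\frac i{2\pi}\sum d\xi_j\wedge d\bar\xi_j$ at $p$. With $y=1/w$, write the nearby leaves as $\gamma(y;\xi,\bar\xi)\in\mathbb P^d$. By analyticity we may replace $\bar\xi$ by an independent variable $\eta$.

Since $\alpha$ is invertible and the leaf is embedded, $(y,\zeta)\mapsto\gamma(y;\zeta,0)$ is a holomorphic chart of a tube $|y|<1+\epsilon'$, $|\zeta|<\epsilon'$. In this chart $H=\{y=0\}$. The complexified leaves are graphs $\zeta=Z(y;\xi,\eta)$ with $Z(0;\xi,\eta)=Z(y;\xi,0)=\xi$. The real leaves are therefore

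$$\zeta=\xi+\mu(y)\bar\xi+O(|\xi|^2),\qquad\mu(0)=0.$$

The function $v=V+t\log|y|^2$ is real-analytic in the tube, and $\partial v$ is holomorphic along the leaves. So $\partial v$ extends to a holomorphic 1-form $\vartheta$ in the variables $(y,\xi,\eta)$. Because $\bar\partial\partial v$ is pulled back from $H$,

$$d\vartheta=\sum h_{jk}(\xi,\eta)\,d\eta_k\wedge d\xi_j,\qquad h(0,0)=1.\tag{10}$$

This form vanishes on $\eta=0$. There $\vartheta=d\phi$ for a holomorphic function $\phi(y,\zeta)$, which we normalize by $\phi(0,0)=v(0,0)/2$. Put $W=v-2\operatorname{Re}\phi$.

The complexified components of $\partial W$ vanish at $\eta=0$. Hence $W=O(|\zeta|^2)$ and

$$\partial_\zeta W=A\bar\xi,\qquad\partial_yW=B\cdot\bar\xi,$$

with analytic $A$ and $B$. Here $B=O(|\zeta|)$, since $\partial_yW=O(|\zeta|^2)$.

Restrict (10) to a slice $y=\text{const}$ at $\xi=0$. It reads $\sum(A\,d\bar\xi)_j\wedge(d\xi+\mu\,d\bar\xi)_j=\sum d\bar\xi_j\wedge d\xi_j$. Thus $A=1$ on the central leaf and $\mu$ is symmetric. By Euler's identity, the quadratic part of $W$ is

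$$W_2=\operatorname{Re}(\zeta\cdot\bar\xi)=|\xi|^2+\operatorname{Re}(\bar\xi^{T}\mu\bar\xi).\tag{11}$$

The map $\xi\mapsto\xi+\mu\bar\xi$ is invertible for every $y$, so $1$ is never a singular value of the symmetric matrix $\mu$. Since $\mu(0)=0$, we have $\|\mu\|<1$ throughout. Therefore $W\ge c|\zeta|^2$ in a thin tube. Moreover $\int e^{-W_2}d^{2m}\xi=\pi^mJ^{-1/2}$, and $d^{2m}\zeta=J\,d^{2m}\xi$ on the central leaf.

Introduce the vector field and the measure

$$Y=\partial_y-\ell\cdot\partial_\zeta,\quad\ell=(A^T)^{-1}B,\qquad d\lambda=J(y)^{-1/2}d^2y\,d^{2m}\zeta,$$

where $J(y)$ is taken on the central leaf. They satisfy

$$YW=0,\qquad\operatorname{div}_\lambda Y=O(|\zeta|).\tag{12}$$

The first identity is exact by construction. Its quadratic part is $\partial_yW_2=\ell_1\cdot\partial_\zeta W_2$, with $\ell_1$ the linear part of $\ell$. Multiply this by $e^{-W_2}$ and integrate by parts in $\zeta$. Since $\int e^{-W_2}d^{2m}\zeta=\pi^mJ^{1/2}$, we get $\partial_y\log J^{1/2}=-\operatorname{div}_\zeta\ell_1$. This proves the second relation in (12).

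Let $\varsigma=\pm\sqrt{2R}$, with the sign of $G$. By (3), $\varsigma$ is analytic near $\Gamma$ and $X\varsigma=|X|_g$ on $\Gamma$. Fix a small $\delta$ and take $\Omega=\{\varsigma\ge-\delta\}$. Choose three cutoffs:

- a radial $\chi(\zeta)$, equal to 1 near $0$ and supported in $|\zeta|<\delta$;
- $\kappa(\varsigma)$, equal to 1 for $|\varsigma|\le\delta$ and to 0 for $|\varsigma|\ge2\delta$;
- $\kappa_-$, equal to $\kappa$ inside the droplet and to 1 outside.

With $f_p$ regarded as a function of $y$, the beam is

$$\Psi_p=c_\hbar\,\chi\kappa_-\,f_p\,y^{-n}e^{\phi/\hbar},\qquad|\Psi_p|^2e^{-Q/\hbar}=c_\hbar^2\chi^2\kappa_-^2|f_p|^2e^{-(R+W)/\hbar}.\tag{13}$$

It is exponentially close to a polynomial. Where a cutoff varies, either $W\ge c$ or $\check Q-V\ge c$. Hence $|\bar\partial\Psi_p|_{FS}^2e^{-\check Q/\hbar}\le Ce^{-c/\hbar}$ in the Fubini–Study metric.

We use Hörmander's theorem [15]: if $i\partial\bar\partial\varphi\ge\omega_{FS}$ on $\mathbb C^d$, then $\bar\partial u=\bar\partial\Psi_p$ has a solution with $\int|u|^2e^{-\varphi}dv\le C\int|\bar\partial\Psi_p|_{FS}^2e^{-\varphi}dv$. Take $\varphi=\check Q/\hbar+(d+1)\log(1+|z|^2)$. Then $P_p=\Psi_p-u$ is entire and square integrable against $e^{-\varphi}$, so $P_p\in\mathcal P_n$. Moreover

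$$\|P_p-\Psi_p\|\le Ce^{-c/\hbar},\qquad|P_p-\Psi_p|^2e^{-\check Q/\hbar}\le Ce^{-c/\hbar}\quad\text{on }\Omega\cup H.\tag{14}$$

The first bound uses the growth of $Q$. The second follows from the interior estimate for $\bar\partial$ on Fubini–Study balls of radius $\hbar$, where the weight changes by a bounded factor.

*Next we compute the overlap of a beam with any $P\in\mathcal P_n$.* Let $\mathcal H=L^2(H,\hbar^{-m}\nu)$. On the leaf $q$, let $M_P(q)=\int|P|^2e^{-Q/\hbar}dG\,d\theta$, taken over $|\varsigma|\le2\delta$. For a small $c$ put

$$N_P(p)^2=\int M_P(q)\,e^{-c\,\mathrm{dist}(p,q)^2/\hbar}d\nu(q).$$

Since $\int M_P\,d\nu\le C\|P\|^2$, both $\sup N_P$ and $\|N_P\|_{\mathcal H}$ are at most $C\|P\|$.

On each leaf $|P|^2e^{-V/\hbar}$ is bounded and subharmonic, so its circular means do not increase with $G$. In the layer $0\le G\le\hbar^{1/2}$ we have $R\le C\hbar$. Therefore

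$$\int_0^{2\pi}|P|^2e^{-V/\hbar}d\theta\le C\hbar^{-1/2}M_P(q),\qquad\hbar^{1/2}\le G\le\infty.\tag{15}$$

At $G=\infty$ this gives $\|a_P\|_{\mathcal H}\le C\|P\|$.

The ratio $F=P/(c_\hbar f_py^{-n}e^{\phi/\hbar})$ is holomorphic in the tube. It satisfies $F(0,0)=a_P(p)$ and $c_\hbar|F|e^{-W/2\hbar}\asymp|P|e^{-V/2\hbar}$. We have

$$\langle P,\Psi_p\rangle=c_\hbar^2\int F\chi\kappa_-|f_p|^2e^{-(R+W)/\hbar}dv.\tag{16}$$

On the orbit, (3) reads $\det g\,dv=|X|_g^2J^{-1}d^2y\,d^{2m}\zeta$. So (4) says that $|f_p|^2dv=|X|_g\,d\lambda$ there. On the orbit we also have $Y=-X/y$, whence $-\bar Y\varsigma/y=|X|_g$. Consequently, in the collar,

$$|f_p|^2dv=\big(-\bar Y\varsigma/y+O(|\varsigma|+|\zeta|)\big)\,d\lambda.\tag{17}$$

We now write the Gaussian as the derivative of a smoothed step, as in the planar $\bar\partial$-method [4]. Put $\Xi=\int_{-\infty}^\varsigma\kappa(s)e^{-s^2/2\hbar}ds$. Then $\bar Y\Xi=\kappa e^{-R/\hbar}\bar Y\varsigma$. Outside the collar $\Xi$ equals a constant $\Xi_\infty=\sqrt{2\pi\hbar}+O(e^{-c/\hbar})$.

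Integrate $F/y$ against the divergence of the compactly supported field $\chi\,\Xi\,e^{-W/\hbar}\bar Y$. Using $\bar YW=0$, $\partial_{\bar y}y^{-1}=\pi\delta(y)$ and $J(0)=1$, we obtain the exact identity

$$\begin{aligned}\int F\chi\kappa\,e^{-(R+W)/\hbar}\Big(-\frac{\bar Y\varsigma}{y}\Big)d\lambda={}&\pi\Xi_\infty\int_{y=0}F\chi e^{-W/\hbar}d^{2m}\zeta\\&+\int\frac Fy\,\Xi\,e^{-W/\hbar}\operatorname{div}_\lambda(\chi\bar Y)\,d\lambda.\end{aligned}\tag{18}$$

Three errors arise when (17) and (18) are inserted in (16). Recall that $c_\hbar\asymp\hbar^{-m/2-1/4}$.

- The region $\varsigma>\delta$ contributes $O(e^{-c/\hbar})\|P\|$ to (16).
- By Cauchy–Schwarz, the remainder in (17) contributes at most
$$Cc_\hbar N_P\Big(\int(\varsigma^2+|\zeta|^2)e^{-c(\varsigma^2+|\zeta|^2)/\hbar}\,d\varsigma\,d^{2m}\zeta\Big)^{1/2}\le C\hbar^{1/2}N_P .$$
- In the last term of (18), $\operatorname{div}_\lambda(\chi\bar Y)=O(|\zeta|)$ by (12), and $|y|^{-1}d\lambda\asymp e^{-G/2}dG\,d\theta\,d\nu$. We have $\Xi\le C\hbar^{1/2}$ everywhere, and $\Xi\le C\hbar^{1/2}e^{-R/\hbar}$ for $G\le\hbar^{1/2}$. With (15), this gives $\int|P|^2e^{-V/\hbar}\,\Xi\,e^{-G/2}dG\,d\theta\le CM_P$ on each leaf. By Cauchy–Schwarz, this term contributes at most $Cc_\hbar N_P(\hbar^{1/2}\hbar^{m+1})^{1/2}\le C\hbar^{1/2}N_P$.

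Since $\pi c_\hbar^2\sqrt{2\pi\hbar}=(\pi\hbar)^{-m}$, we arrive at

$$\langle P,\Psi_p\rangle=I_P(p)+O(\hbar^{1/2})N_P(p)+O(e^{-c/\hbar})\|P\|,\tag{19}$$

$$I_P(p)=(\pi\hbar)^{-m}\int_{y=0}F\chi e^{-W/\hbar}d^{2m}\zeta.$$

For $P\in\mathcal P_{n-1}$ we have $F(0,\zeta)=0$. Thus the component of $P_p$ in $\mathcal P_{n-1}$ has norm $O(\hbar^{1/2})$. On $y=0$ we have $W=|\zeta|^2+O(|\zeta|^3)$. Taking $P=P_p$ in (19) and using (14) therefore gives $\|\Psi_p\|=1+O(\hbar^{1/2})$.

If $W$ is replaced by $|\zeta|^2$ in $I_P$, the mean value property gives $a_P(p)(1+O(e^{-c/\hbar}))$. On $y=0$ we have $|F|e^{-W/2\hbar}\asymp|a_P(q)|$, where $q$ is the point $\zeta$ of $H$. So the replacement costs at most

$$C\hbar^{-m}\int|a_P(q)|\,\big(|\zeta|+|\zeta|^3/\hbar\big)e^{-|\zeta|^2/4\hbar}d^{2m}\zeta.$$

The term $|\zeta|$ allows for an extra factor $1+O(|\zeta|)$ in the integrand of $I_P$. By Schur's test, with or without such a factor,

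$$\|I_P-a_P\|_{\mathcal H}\le C\hbar^{1/2}\|a_P\|_{\mathcal H}.\tag{20}$$

*It remains to show that the beams span the shell.* Define two operators from $\mathcal P_n$ to $\mathcal H$ by $\mathcal LP=a_P$ and $(\mathcal TP)(p)=\langle P,P_p\rangle$. We know that $\|\mathcal L\|\le C$ and $\ker\mathcal L=\mathcal P_{n-1}$. By (14), (19) and (20), $\|\mathcal T-\mathcal L\|\le C\hbar^{1/2}$.

Let $b=a_P$. Then $(\mathcal T\mathcal L^*b)(p)=\langle a_P,a_{P_p}\rangle_{\mathcal H}$. By (14), up to $O(e^{-c/\hbar})|a_P(q)|$,

$$a_P(q)\overline{a_{P_p}(q)}=F\chi e^{-W/\hbar}\,\frac{|f_p(\infty)|^2}{|f_q(\infty)|^2}.$$

Also $d\nu=\pi^{-m}(1+O(|\zeta|))d^{2m}\zeta$. So (20) gives $\|\mathcal T\mathcal L^*b-b\|\le C\hbar^{1/2}\|b\|$.

It follows that $\mathcal L\mathcal L^*=1+O(\hbar^{1/2})$ on the range of $\mathcal L$. All nonzero singular values of $\mathcal L$ are thus $1+O(\hbar^{1/2})$. With $\Pi$ the projector of $\mathcal P_n$ onto $\mathcal G_n$,

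$$\mathcal L^*\mathcal L,\quad\mathcal T^*\mathcal L,\quad\mathcal T^*\mathcal T=\Pi+O(\hbar^{1/2})\tag{21}$$

in operator norm. The first relation is (6). The second, with (14), is (5).

To obtain the density, fix $z\in\Omega$ on the leaf $q$, and write $W_p$ for the function $W$ of the beam $p$. The form (11) is even and $\mu$ is smooth. Hence $W_p(z)$ equals this form at $z$, evaluated on the displacement from $q$ to $p$, up to cubic terms. Laplace's method in $p$ gives

$$\hbar^{-m}\int|\Psi_p(z)|^2e^{-Q(z)/\hbar}d\nu(p)=\big(1+O(\hbar^{1/2})\big)\sigma(z).\tag{22}$$

Let $k\in\mathcal P_n$ represent evaluation at $z$. Then $\|\Pi k\|^2=\sigma_n(z)e^{Q(z)/\hbar}$ and $\mathcal Tk(p)=\overline{P_p(z)}$. We also have $\|k\|^2\le C\hbar^{-d}e^{\check Q(z)/\hbar}$. In the collar this is the submean inequality on balls of radius $\hbar^{1/2}$, and the maximum principle on the leaves extends it to the exterior.

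The estimates on $\mathcal L$ and $\mathcal T-\mathcal L$ give $\|\mathcal Tk\|=\|\Pi k\|+O(\hbar^{1/2})\|k\|$. Since $\hbar^{1/2-d/2}\asymp\hbar^{1/4}c_\hbar$, equations (14) and (22) prove (7).

Finally, $\mathcal T^*\mathcal T=\hbar^{-m}\int|P_p\rangle\langle P_p|\,d\nu$. Replacing each $P_p$ by $\Pi P_p$ changes this operator by $O(\hbar^{1/2-m})$ in trace norm. By (21), the result differs from $\Pi$ by $O(\hbar^{1/2})\dim\mathcal G_n$ in trace norm. The trace norm bounds the $L^1$ norm of the density, so (14) and (22) prove (8). This completes the proof of Theorem 1.

*We turn to Theorem 2.* Place the minimum of $Q$ at the origin, let $c$ bound the Hessian from below, and write $\oint$ for the mean over $|w|=1$. For $b\in\mathbb C^d$ we seek a loop $\gamma_b$ in the Sobolev space $W^{1,2}$ with Fourier series

$$\gamma_b=bw+\sum_{k\le0}\gamma_kw^k,\qquad\varpi:=\partial Q(\gamma_b)=\sum_{k\le-1}\varpi_kw^k.\tag{23}$$

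For a uniform field in the plane, (23) is the condition on the Schwarz function that fixes the harmonic moments. The number $\tau=\varpi_{-1}\cdot b$ is real, because $\oint\partial_\theta Q(\gamma_b)=0$.

Let a dot denote the difference of two solutions, or a variation in $b$. Convexity gives

$$2\operatorname{Re}\dot\varpi\cdot\dot\gamma\ge c|\dot\gamma|^2\quad\text{on }|w|=1.\tag{24}$$

The product $\dot\varpi\cdot\dot\gamma$ is bounded and holomorphic for $|w|>1$. It vanishes at infinity if $\dot b=0$, so solutions are unique.

The set of $b$ with a solution contains $0$, and it is closed. Indeed, (24) against the zero solution and the convexity inequality for $\partial_\theta\gamma_b$ give $c\oint|\gamma_b|^2\le2\tau$ and $c\oint|\partial_\theta\gamma_b|^2\le2\tau$. Averaging the tangent plane inequality for $Q$ gives $2\tau\le\oint Q(2bw)-Q(0)$. So solutions are bounded in $W^{1,2}$ locally uniformly in $b$, and weak limits are solutions.

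The set is also open. Let $\mathsf P$ project on the modes $k\le0$, so that (23) reads $\mathsf P\nabla Q(\gamma_b)=0$. Its linearization is $x\mapsto\mathsf P\mathsf Hx$ on the range of $\mathsf P$, where $\mathsf H(\theta)\ge c$ is the Hessian along the loop. Coercivity, applied to $x$ and to $x'=\partial_\theta x$, gives

$$c\|x\|_2\le\|\mathsf P\mathsf Hx\|_2,\qquad c\|x'\|_2\le\|(\mathsf P\mathsf Hx)'\|_2+\|\mathsf H'\|_2\|x\|_\infty.$$

The last term is absorbed by interpolation. These bounds are uniform along the segment from $\mathsf H$ to the identity, so the linearization is invertible on $W^{1,2}$.

By the implicit function theorem, $\gamma_b$ exists for all $b$ and is analytic in $b$. Uniqueness gives $\gamma_b(e^{i\theta}w)=\gamma_{e^{i\theta}b}(w)$. Hence $\gamma_b$ and $\varpi$ continue analytically across the circle. So does $h_b(w)$, the bounded harmonic extension of $Q(\gamma_b)$ to $|w|>1$.

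We claim that $b\mapsto\gamma_b(w_0)$ is a diffeomorphism of $\mathbb C^d$ for each $|w_0|\ge1$. It suffices to show that it is a proper immersion.

For $|w_0|>1$, (24) and the maximum principle give $\operatorname{Re}\dot\varpi\cdot\dot\gamma>0$ at $w_0$ whenever $\dot b\ne0$. So the map is an immersion. The inequality $Q(z)\ge h_b+2\operatorname{Re}\varpi\cdot(z-\gamma_b)$ extends from the circle to $|w|>1$. With Harnack's inequality it gives properness:

$$Q(\gamma_b(w_0))-Q(0)\ge h_b(w_0)-Q(0)\ge\frac{|w_0|-1}{|w_0|+1}\,\frac c2|b|^2.$$

For $|w_0|=1$ we may take $w_0=1$. Suppose that $x=x_1w+O(1)$ and $x^*=x_0^*+O(1/w)$ are holomorphic on $|w|\ge1$, vanish at $w=1$, and obey $2\operatorname{Re}x\cdot x^*\ge c|x|^2$ on the circle. There $-w/(w-1)^2=|w-1|^{-2}$. Averaging the holomorphic function $-w\,x\cdot x^*/(w-1)^2$ gives

$$-2\operatorname{Re}x_1\cdot x_0^*\ge c\oint\Big|\frac x{w-1}\Big|^2\ge c|x_1|^2.$$

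The choice $(x,x^*)=(\dot\gamma,\dot\varpi)$ shows that $\dot\gamma(1)=0$ forces $\dot b=0$. The choice $(\gamma_b-\gamma_b(1),\varpi-\varpi(1))$ gives $c|b|\le2|\partial Q(\gamma_b(1))|$. This proves the claim.

We can now define $U(\gamma_b(w),w)=h_b(w)$. Comparing values on the circle and at infinity gives $\dot h_b=2\operatorname{Re}\varpi\cdot\dot\gamma$ and $w\partial_wh_b=w\varpi\cdot\gamma_b'-\tau$. Thus

$$\partial U=\varpi\cdot dz-\tau\,dw/w.\tag{25}$$

The function $U$ depends only on $z$ and $s=\log|w|^2$, and $U=Q$ at $s=0$.

The coefficients in (25) are holomorphic along the graphs of the $\gamma_b$, so these graphs are null directions of $\partial\bar\partial U$. At fixed $w$ the real Hessian of $U$ is $2\operatorname{Re}\dot\varpi\cdot\dot\gamma>0$. Hence $U$ is plurisubharmonic, with no other null directions.

For $b\ne0$ we have $\gamma_b'(w)\ne0$, since $iw\gamma_b'$ is the variation with $\dot b=ib$. Therefore $U_{ss}>0$ for $z\ne0$. Also $U_s=-\tau\le0$ and $U\ge Q(0)$. So at fixed $z\ne0$, the function $\tau(z,s)$ decreases strictly to $0$ as $s\to\infty$.

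Consider

$$\check V(z)=\min_{s\ge0}\big(U(z,s)+ts\big).$$

Kiselman's principle [16] states that the infimum over $w$ of a plurisubharmonic function depending only on $z$ and $|w|$ is plurisubharmonic. So $\check V$ is plurisubharmonic. It equals $Q$ where $\tau(z,0)\le t$. Elsewhere it is smaller than $Q$, and the minimum is attained at the unique $s=G(z)>0$ where $\tau=t$.

The function $E(b)=h_b(\infty)$ has differential $2\operatorname{Re}\varpi_{-1}\cdot db$. By (24) it is strongly convex, with its minimum at $0$. Since $2\tau$ is the radial derivative $\lambda\partial_\lambda E(\lambda b)$ at $\lambda=1$, the set $\{\tau=t\}$ is an analytic radial graph $b=r(p)p$ over the unit sphere.

Put $\Phi(wp)=\gamma_{r(p)p}(w)$. By the preceding two paragraphs, $\Phi$ is an analytic diffeomorphism of $\{|u|\ge1\}$ onto $\{\tau(z,0)\ge t\}$. The expansion (23) extends it across $H$, and compactness extends it to an inner collar.

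On the leaves $\check V=h_b+t\log|w|^2$, which is harmonic and has the required growth. The maximum principle on each leaf then shows that $\check V=\check Q$. By (25), $\partial V=\varpi\cdot dz=\partial Q$ on $\Gamma$. So the edge is regular, and $S_t$ is the image of the ball $\{\tau\le t\}$ under $b\mapsto\gamma_b(1)$.

Differentiating the minimum in $t$ gives $\partial_tR=-G$. By (3), $R=G^2/(2|\partial G|_g^2)+O(G^3)$. Comparing the terms linear in $G$ gives (9), and Theorem 2 is proved.

Together the theorems give the growth law. Integrate (8) across the ridge and use (3) and (4). Weakly,

$$\hbar^m\sigma_n\,dv\;\longrightarrow\;\pi^{-d}\det g\;|\partial G|_g^2\,\delta(G)\,dv=\frac{d\theta}{2\pi}\,d\nu .$$

The new electrons are distributed by harmonic measure on each orbit, and by Liouville measure among the orbits. The bulk density is $(\pi\hbar)^{-d}\det g$ [8]. One shell therefore advances the edge to $G=\hbar|\partial G|_g^2$, which is the displacement prescribed by (9) for the time step $\hbar$.

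The factor $J$ can be checked on $Q=\sum_j(|z_j|^2-\epsilon_j\operatorname{Re}z_j^2)$ with $0\le\epsilon_j<1$. The solutions of (23) have components $b_jw+\epsilon_j\bar b_j/w$. On the orbit in the $z_1$-plane, $J=\prod_{j\ge2}(1-\epsilon_j^2)$. The planar orthogonal polynomial of degree $n$ in $z_1$ belongs to $\mathcal G_n$. Integration over the other variables multiplies its squared norm by exactly $(\pi\hbar)^mJ^{-1/2}$, and this is the factor given by (6).

We have assumed analyticity near the edge, and we do not claim that the error terms are optimal. For $d=1$ sharper expansions are known [3–5], so the new content lies in $d>1$. Theorem 2 shows that an analytic strongly convex potential produces no finger-tip singularity in any dimension. The wave functions at the singular times of other potentials are not covered here.
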